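\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rema}[thm]{}
\numberwithin{equation}{section}

\begin{document}

\title[Unipotent almost characters and character sheaves]{On the scalars
relating unipotent almost characters and character sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
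\subjclass{Primary 20C33; Secondary 20G40}
\keywords{Finite groups of Lie type, unipotent characters, character
sheaves, elliptic elements}

\begin{abstract}
By a theorem of Shoji, every unipotent almost character of a finite Chevalley
group $G(q)$ is a scalar multiple of the characteristic function of a
character sheaf. Geck reduced the computation of these scalars to prime
fields, and they have been worked out type by type, with gaps in type $E_8$.
We determine them for all types and all prime powers $q$. The support of a
cuspidal unipotent character sheaf meets a suitable elliptic cross-section in
exactly one point. This point is rational over the prime field, and with the
normalisation that it provides, all the scalars equal $1$. We also determine
the scalar of every Frobenius-stable cuspidal character sheaf, unipotent or
not, on a split or twisted simple group of adjoint type.
\end{abstract}

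\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\overline{\F}_p$ and let $F$ be
the Frobenius map of an $\F_q$-structure on $G$. Lusztig's approach to the
character table of $G^F$ compares two orthonormal bases of class functions.
One consists of the almost characters $R_x$, which are explicit linear
combinations of irreducible characters \cite{Lbook}. The other consists of
the characteristic functions $\chi_A$ of character sheaves \cite{CS}. When
the centre of $G$ is connected, Shoji \cite{S1}, \cite{S2} proved that
$R_x=\zeta\chi_A$ for a suitable $A$ and a scalar $\zeta$ of absolute
value~$1$. To obtain actual character values one needs $\zeta$. The essential
case is that of a cuspidal character sheaf on a simple group. Then $\chi_A$
is supported on one conjugacy class $C$ of $G$, and the task is to specify an
element $g_1\in C^F$ and to compute $R_x(g_1)$.

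For unipotent $A$ and split $F$, Geck \cite[Prop.~3.4]{G19} showed that
replacing $q$ by $q^m$ replaces $\zeta$ by $\zeta^m$. This leaves one
computation for each type and each prime. The scalars of cuspidal unipotent
character sheaves are known for split classical groups by Shoji \cite{S97},
\cite{S09}; see also Waldspurger \cite{Wa} for large $q$. They are known in
types $G_2$, $F_4$, $E_6$, $E_7$ by work of Lusztig \cite{L86},
Marcelo--Shinoda \cite{MS}, Geck \cite{G19}, \cite{G21} and Hetz \cite{H19},
\cite{H22}. In type $E_8$, Hetz \cite{H25} has settled the sheaves with
unipotent support (see also his thesis \cite{Hth}), and regular supports are
accessible through Steinberg's cross-section, as in \cite{G21}. We know of no
treatment of the other cuspidal character sheaves in type $E_8$; there are six
of them if $p\geq 5$.

Our main result, Theorem~\ref{main}, covers all types and all $q$ by one
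argument. Let $A$ be cuspidal unipotent, and let $w$ have minimal length in
the elliptic class of the Weyl group that Lusztig \cite{Lrat} attaches to its
label $x$. We show that $C\cap BwB$ is a single orbit of the Borel subgroup
$B$, that it contains a distinguished point $g_1\in G(\F_p)$, and that for
split $F$
\[ R_x(g)=q^{l(w)/2}\qquad\text{for all $g\in C^F\cap BwB$}.\]
Thus $\zeta=1$. It follows that $\zeta=1$ for every unipotent character sheaf,
with a normalisation defined over $\F_p$ (Corollary~\ref{all}). This contains
Geck's result. It also answers, for these classes $C$, the question in
\cite[Remark~4.5]{G19} of how to single out a representative. For twisted
groups we obtain a closed formula for the scalars of cuspidal unipotent
character sheaves, and Theorem~\ref{nonuni} treats all cuspidal character
sheaves on simple adjoint groups. We do not treat non-unipotent character
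sheaves on groups that are not adjoint, nor the Suzuki and Ree groups.

Several of the ideas have predecessors. The use of Hecke algebras and Bruhat
cells to find scalars is due to Geck and Hetz \cite{G11}, \cite{G21},
\cite{H19}, \cite{H25}. Classes of codimension $l(w)$ meeting $BwB$ were
studied by Lusztig \cite{Lfrom}, \cite{Lstr}. He proved a homogeneity theorem
for unipotent classes \cite{Lhom}, and in \cite{Lcl} he used it to compute
multiplicities of cuspidal character sheaves in types $F_4$ and $E_8$ for
$p=2$. We argue in the opposite direction. A known multiplicity $\pm1$ forces
homogeneity, whether or not $C$ is unipotent, and homogeneity turns $R_x(g_1)$
into a trace on a Hecke algebra. No new machine computation is involved, but
we do rely on the published classification tables.

Section~\ref{sec2} collects the results that we quote and compares two lists of
integers drawn from them. The main theorem is stated and proved in
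Section~\ref{sec3}. Section~\ref{sec4} deals with non-cuspidal character sheaves
and with type $E_8$, and Section~\ref{sec5} with the non-unipotent case.

\begin{rema} {\bf Notation.} We fix a prime $\ell\neq p$ and identify
$\overline{\Q}_\ell$ with $\C$. Square roots of powers of $p$ are taken
positive. For class functions on a finite group $\Gamma$ we put
$\langle f,f'\rangle=|\Gamma|^{-1}\sum_g f(g)\overline{f'(g)}$, and we extend
class functions linearly to $\C\Gamma$. The $d$-th cyclotomic polynomial is
denoted by $\Phi_d$.
\end{rema}

\section{Cuspidal character sheaves and elliptic classes} \label{sec2}

From now on $G$ is simple of adjoint type. For unipotent characters and
unipotent character sheaves this is no restriction, since they are pulled back
from the adjoint quotient. Fix a pinning, with Borel subgroup $B=UT$, Weyl
group $W$ and length function $l$. Let $F_0$ be the corresponding split
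Frobenius map over $\F_p$. We consider Frobenius maps $F=\sigma\circ F_0^f$,
where $q=p^f$ and $\sigma$ is a graph automorphism preserving the pinning. We
call $F$ \emph{split} if $\sigma=1$. The Tits representative $\dot w$ of $w\in
W$ is fixed by $F_0$, and also by $\sigma$ if $\sigma(w)=w$.

We call $w$ \emph{minimal} if it has minimal length in its conjugacy class in
$W$, and \emph{elliptic} if it has no eigenvalue $1$ in the reflection
representation. For elliptic $w$, the homomorphism
\[\beta\colon T\to T,\qquad t\mapsto \dot w^{-1}t\dot w\,t^{-1},\]
is surjective with finite kernel $T^w$.

\begin{rema}\label{param}
Let $W'$ be a Weyl group. By \cite[4.23]{Lbook}, the unipotent characters
$\rho_x$ of a split group with Weyl group $W'$ are labelled by a set $X(W')$.
This set carries a pairing $\{\;,\;\}$ and contains an element $x_\epsilon$ for
each $\epsilon\in\Irr(W')$; the numbers $\{x,x_\epsilon\}$ are rational. For
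$y\in W'$, the Deligne--Lusztig character $R_y$ satisfies
\[ \mu(x,y):=\sum_{\epsilon\in\Irr(W')}\epsilon(y)\{x,x_\epsilon\}
=\delta_x\langle\rho_x,R_y\rangle,\]
where the sign $\delta_x$ is such that $\delta_x$ times the Alvis--Curtis dual
of $\rho_x$ is a character. In particular, $\delta_x=(-1)^{\operatorname{rank}W'}$
if $\rho_x$ is cuspidal.

Let $\cL$ be a Kummer local system on $T$. Its stabiliser $W_\cL$ in $W$ is a
reflection subgroup. For $y\in W_\cL$ let $K_y^\cL$ be the complex on $G$
defined in \cite[2.4]{CS}, and let $\hat G_\cL$ be the set of simple
constituents of the perverse cohomology sheaves of these complexes. The sets
$\hat G_\cL$, for $\cL$ up to $W$-conjugacy, partition the set of character
sheaves. The unipotent character sheaves are those for which $\cL$ is trivial.
By \cite[23.1]{CS} and \cite[3.10]{Lcl}, there is a bijection $\hat G_\cL\to
X(W_\cL)$, $A\mapsto x_A$, such that
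\begin{equation}\label{mult}
\sum_i(-1)^i\bigl(A:{}^p\!H^iK_y^\cL\bigr)=\pm\mu(x_A,y)\qquad(y\in W_\cL).
\end{equation}
The left hand side depends only on the $W$-orbit of $(y,\cL)$; see
\cite[6.5]{CS}.
\end{rema}

\begin{rema}\label{shoji}
For each $F$-stable character sheaf $A$, choose $\phi_A\colon F^*A\cong A$ as
in \cite[25.1]{CS}. The characteristic functions $\chi_{A,\phi_A}$ are
orthonormal \cite[25.7]{CS}. By Shoji's theorem \cite[5.7]{S1},
\cite[3.2, 4.1]{S2}, which holds for all $p$ (see the comments on
\cite[Theorem~2.7]{G19}), the almost character $R_x$ with label $x=x_A$ satisfies
\[ R_x=(-1)^{\dim\operatorname{supp}A}\,\zeta_A\,\chi_{A,\phi_A},
\qquad |\zeta_A|=1.\]
Every unipotent character sheaf is $F_0$-stable.

Let $\rho_\epsilon$ ($\epsilon\in\Irr(W^F)$) be the unipotent principal series
characters of $G^F$, and let $R_x$ be a unipotent almost character. The numbers
$\langle R_x,\rho_\epsilon\rangle$ are entries of a Fourier matrix and do not
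depend on $q$. For split $F$ we use the standard labelling, in which
$\rho_\epsilon=\rho_{x_\epsilon}$ and $\langle R_x,\rho_\epsilon\rangle=
\{x,x_\epsilon\}$; see \cite[12.6]{Lbook} and \cite[Remark~2.2]{G19}. For
$\sigma\neq1$, the function $R_x$ is defined only up to a root of unity, which
we fix independently of $q$.
\end{rema}

\begin{rema}\label{cusp}
Let $A$ be cuspidal. By cleanness \cite{Lcl}, $A$ is the extension by zero of
$\cE[\dim C]$, where $\cE$ is a local system on a single conjugacy class $C$.
The dimension of $C$ is even, and we put
\[ c=c(A)=\dim G-\dim C.\]
Since $G$ is adjoint, $\cE$ has rank one, by the classification recalled in the
proof of Lemma~\ref{num}. So, for each $g\in C$, it corresponds to a linear
character $\lambda_g$ of $C_G(g)$ that is trivial on $C_G^\circ(g)$.

Suppose that $A$ is $F$-stable and let $g_1\in C^F$. We may choose $\phi_A$ to
act on the stalk $\cE_{g_1}$ by $q^{c/2}$. We then write $\chi_{g_1}$ for
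$\chi_{A,\phi_A}$. This function vanishes outside $C^F$, and
\begin{equation}\label{chi}
\chi_{g_1}(hg_1h^{-1})=q^{c/2}\lambda_{g_1}\bigl(h^{-1}F(h)\bigr)
\qquad\text{if $h^{-1}F(h)\in C_G(g_1)$};
\end{equation}
see \cite[4.1]{G19}. With this choice, $\zeta_A=q^{-c/2}R_x(g_1)$. Moreover,
$|R_x(g)|=q^{c/2}$ for all $g\in C^F$.
\end{rema}

\begin{rema}\label{cusppar}
Let $A\in\hat G_\cL$ be cuspidal, and let $y\in W_\cL$ be non-elliptic in $W$.
After conjugating $(y,\cL)$, we may assume that $y$ lies in a proper standard
parabolic subgroup of $W$. Then $K_y^\cL$ is induced from a proper Levi subgroup
and has no cuspidal constituent (cf.\ \cite[3.3]{Lcl}). Thus
\begin{equation}\label{nonell}
\mu(x_A,y)=0\qquad\text{unless $y$ is elliptic in $W$}.
\end{equation}
Now $\mu(x_A,y)\neq0$ for some $y$, and a unipotent character orthogonal to
$R_y$ for all non-elliptic $y$ is cuspidal. Hence $W_\cL$ has the same rank as
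$W$, and $\rho_{x_A}$ is cuspidal. A pair $(\cL,x)$ with these two properties,
taken up to $W$-conjugacy, will be called a \emph{cuspidal parameter}. So
$A\mapsto(\cL,x_A)$ is an injection from cuspidal character sheaves to cuspidal
parameters.
\end{rema}

\begin{rema}\label{classes}
To each cuspidal unipotent character $\rho_x$ of a split group, Lusztig
\cite[Theorem~2.13 and its proof]{Lrat} attaches an elliptic class of the Weyl
group, whose elements $w$ satisfy
\begin{equation}\label{one}
\mu(x,w)=\pm1.
\end{equation}
There is no such $\rho_x$ in type $A_n$ ($n\geq 1$). In types $B_n$ and $C_n$
there is one if $n=d^2+d$, and $w$ has negative cycles of lengths
$\pi_d=(2d,\ldots,4,2)$. In type $D_n$ there is one if $n=d^2$ with $d$ even,
and $w$ has negative cycles of lengths $\pi'_d=(2d-1,\ldots,3,1)$. There are no
others in classical types. For exceptional types, Table~\ref{tab1} gives the
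characteristic polynomial of $w$ and the minimal length in its class
\cite[Appendix~B]{GP}.

Taking the product over the irreducible factors of $W_\cL$, we obtain a class
of $W_\cL$ for each cuspidal parameter $(\cL,x)$. It satisfies \eqref{one} and
is elliptic in $W$. After conjugation by $W$, it contains an element $w$ that is
minimal in $W$. We call such an $(\cL,w)$ a \emph{test pair} for the parameter,
or for the cuspidal character sheaf with that parameter.
\end{rema}

\begin{table}[htbp]
\caption{Exceptional types. Here $\omega$ and $\eta$ are roots of unity of
order $3$ and $5$. An entry $H\colon\mathcal O$ in the last column means that
the semisimple part has centraliser $H$, and that the unipotent part lies in
$\mathcal O$ in the first factor and is regular in the second, if there is one.
For the prime indicated, this class is replaced by the unipotent class shown.}
\label{tab1}
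{\small
$\begin{array}{llrll}\hline
& w & l(w) & \rho_x & \text{supporting classes}\\ \hline
G_2&\Phi_6&2&G_2[-1],\ G_2[\omega^{\pm1}]&\text{regular}\\
&\Phi_3&4&G_2[1]&G_2(a_1)\\ \hline
F_4&\Phi_{12}&4&F_4[\omega^{\pm1}],\ F_4[\pm i]&\text{regular}\\
&\Phi_8&6&F_4[-1]&C_3{\times}A_1\colon(4,2);\quad p=2\colon F_4(a_1)\\
&\Phi_6^2&8&F_4^{I}[1]&B_4\colon(5,3,1);\quad p=2\colon F_4(a_2)\\
&\Phi_4^2&12&F_4^{II}[1]&F_4(a_3)\\ \hline
E_6&\Phi_3\Phi_{12}&6&E_6[\omega^{\pm1}]&\text{regular}\\ \hline
E_7&\Phi_2\Phi_{18}&7&E_7[\pm\xi]&\text{regular}\\ \hline
E_8&\Phi_{30}&8&E_8[-\omega^{\pm1}],\ E_8[\eta^{\pm1}],\ E_8[\eta^{\pm2}]
&\text{regular}\\
&\Phi_{24}&10&E_8[\pm i]&D_5{\times}A_3\colon(7,3);\quad p=2\colon E_8(a_1)\\
&\Phi_6\Phi_{18}&14&E_8[\omega^{\pm1}]&E_6{\times}A_2\colon E_6(a_3);\quad
p=3\colon E_8(a_3)\\
&\Phi_{12}^2&20&E_8^{I}[1]&D_8\colon(7,5,3,1);\quad p=2\colon E_8(a_5)\\
&\Phi_6^2\Phi_{12}&22&E_8[-1]&E_7{\times}A_1\colon E_7(a_5);\quad
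p=2\colon E_8(b_5)\\
&\Phi_6^4&40&E_8^{II}[1]&E_8(a_7)\\ \hline
\end{array}$}
\end{table}

The next lemma is our only use of the classification of supports. It does not
require us to know which support belongs to which parameter.

\begin{lem}\label{num}
There are as many cuspidal character sheaves on $G$ as cuspidal parameters. The
sum of the numbers $c(A)$ over the former equals the sum of the lengths $l(w)$
of test pairs over the latter.
\end{lem}

\begin{proof}
We use the classification in \cite[\S\S18--23]{CS}, \cite{S1}, \cite{S2}; see
also the appendix of \cite{DLM} and \cite[\S3]{S09}. In type $A_n$ both sets are
empty.

Let $G$ be exceptional. If $W_\cL\neq W$ has full rank, then it has a factor of
type $A$, $B_4$ or $D_8$, and so it has no cuspidal unipotent character. Let $z$
be the number of $\cL$ with $W_\cL=W$. Then each character in Table~\ref{tab1}
gives $z$ cuspidal parameters. By the classification, the cuspidal character
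sheaves are supported on the classes in the last column. The number of sheaves
for a given row is $z$ times the number of characters in that row, and the
classes in that row have codimension $l(w)$.

Now let $G$ be classical. A minimal element with negative cycles of lengths
$p_1\geq\cdots\geq p_k$ has length
\begin{equation}\label{len}
\sum_{i=1}^k(2i-1)p_i=\sum_j(p_j^*)^2
\end{equation}
in types $B_n$ and $C_n$, and $k$ less than this in type $D_n$; see
\cite[\S3.4]{GP}. Here $p^*$ is the dual partition.

If $p=2$, then only the trivial $\cL$ has a stabiliser of full rank. There is a
cuspidal character sheaf exactly when there is a cuspidal unipotent character,
and it is unique. It is supported on the unipotent class with Jordan blocks
$2p_1,\ldots,2p_k$, where $(p_i)$ is $\pi_d$ or $\pi_d'$; see \cite{LS}. (In
type $B_n$ we pass to type $C_n$ by the special isogeny.) By Hesselink's formula
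\cite{Hes}, this class has codimension $\sum(2i-1)p_i$ in type $C_n$, and $k$
less in type $D_n$, as required.

If $p$ is odd, the cuspidal parameters are as follows, with $r,t\geq0$.
{\small
\[\begin{array}{lllll}\hline
G&W_\cL&\text{cycles of $w$}&(a,b)&\text{number}\\ \hline
B_n&B_{r^2+r}{\times}B_{t^2+t},\ r\geq t&\pi_r\cup\pi_t&(r{+}t{+}1,\,r{-}t)
&2,1\\
C_n&B_{r^2+r}{\times}D_{t^2},\ t\text{ even}&\pi_r\cup\pi_t'&
(r{+}t,\,\max(r{-}t,t{-}r{-}1))&2,1\\
D_n&D_{r^2}{\times}D_{t^2},\ r\geq t\text{ both even}&\pi_r'\cup\pi_t'&
(r{+}t,\,r{-}t)&4,2,1\\ \hline
\end{array}\]}%
The numbers of parameters refer to the cases $r>t$, $r=t$ in type $B_n$; to
$t=0$, $t>0$ in type $C_n$; and to $t=0$, $0<t<r$, $t=r$ in type $D_n$.

By \cite[23.2]{CS}, the cuspidal character sheaves are indexed by the pairs
$(a,b)$ in the table, with the same numbers of sheaves for each pair. The
support comes from an orthogonal or symplectic transformation with eigenvalues
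$\pm1$. Its Jordan blocks on the two generalised eigenspaces are
$(2a-1,\ldots,3,1)$ and $(2b-1,\ldots,3,1)$ in the orthogonal case, and
$(2a,\ldots,4,2)$ and $(2b,\ldots,4,2)$ in the symplectic case. Hence
\[ c=2\binom{a+1}{3}+2\binom{b+1}{3},\qquad\text{respectively}\qquad
c=\sum_{j\leq a}j^2+\sum_{j\leq b}j^2.\]
On the other hand, the dual of the cycle type of $w$ has the following parts:
\begin{itemize}
\item in type $B_n$, the numbers $a-1,a-3,\ldots$ and $b-1,b-3,\ldots$, each
twice;
\item in type $C_n$, the numbers $1,\ldots,a$ and $1,\ldots,b$;
\item in type $D_n$, the number $a=k$ once, and the numbers $a-2,a-4,\ldots$
and $b-1,b-3,\ldots$, each twice.
\end{itemize}
Since $m^2+(m-2)^2+\cdots=\binom{m+2}{3}$, formula \eqref{len} gives $l(w)=c$ in
each case.
\end{proof}

\begin{rema}\label{stable}
\emph{An $F$-stable cuspidal character sheaf has a test pair with $F^*\cL\cong
\cL$ and $\sigma(w)=w$.} If $W_\cL=W$, then $\cL$ is determined by $A$ and so is
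$F$-stable. Otherwise $G$ is classical, $p$ is odd, and $\cL$ corresponds, in
the usual coordinates, to an element $\frac12\sum_{i\in I}e_i$ of order $2$ in
$X^*(T)\otimes\Q/\Z$. So $\cL$ is $F_0$-stable. This settles the split case.

In types $E_6$ and $D_4$ we have $W_\cL=W$, and we take for $w$ a bipartite
Coxeter element, which is fixed by $\sigma$. In type $D_n$ with $n>4$ we may
assume that $\sigma$ changes the sign of $e_n$. Take the standard minimal
element $w$, whose cycles occupy consecutive blocks of $\{1,\ldots,n\}$ in order
of decreasing size. The last block is $\{n\}$, so $\sigma(w)=w$. If $W_\cL\neq
W$, take for $I$ a union of blocks of sizes $\pi_r'$ or $\pi_t'$. There are two
blocks of size $1$, so we can arrange that $n\notin I$. Then $\cL$ is fixed by
$\sigma$.
\end{rema}

\section{Determination of the scalars} \label{sec3}

For $w\in W$ put $U_w=U\cap\dot wU^-\dot w^{-1}$, where $U^-$ is opposite to
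$U$. Our main result is the following.

\begin{thm}\label{main}
Let $A$ be a cuspidal unipotent character sheaf on $G$, with label $x$ and
supporting class $C$. Let $w$ be any minimal element of the class attached to
$x$ in \ref{classes}.
\begin{itemize}
\item[(a)] The class $C$ has codimension $l(w)$, and $C\cap BwB$ is a single
orbit under conjugation by $B$. The set $C\cap U_w\dot w$ consists of one point
$g_1$, and $g_1\in G(\F_p)$.
\item[(b)] If $F$ is split, then
\[ R_x(g)=q^{l(w)/2}\qquad\text{for all $g\in C^F\cap BwB$}.\]
In particular, $R_x=\chi_{g_1}$, that is, $\zeta_A=1$.
\item[(c)] Let $F$ be arbitrary, assume that $A$ is $F$-stable, and choose $w$
with $\sigma(w)=w$ (see \ref{stable}). Then $g_1\in G^F$ and
$R_x=\zeta_A\chi_{g_1}$, where
\[\zeta_A=\sum_{\epsilon\in\Irr(W^F)}\epsilon(w)\,
\langle R_x,\rho_\epsilon\rangle.\]
\end{itemize}
\end{thm}

The proof is completed in \ref{proof}. The preparatory steps apply to all
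cuspidal character sheaves. Part (a) of the first lemma is due to Lusztig, and
we prove both parts by his method \cite[5.2]{Lfrom}.

\begin{lem}\label{geom}
Let $w$ be elliptic and minimal, and let $C$ be a conjugacy class of
codimension $c$ which meets $BwB$.
\begin{itemize}
\item[(a)] For $g\in BwB$ we have $C_U(g)=1$, and the projection $B\to T$ embeds
$C_B(g)$ in $T^w$.
\item[(b)] We have $c\leq l(w)$. If $c=l(w)$, then $C\cap BwB$ consists of
finitely many $B$-orbits.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathbf w$ and $\mathbf w_0$ be the lifts of $w$ and of the longest element
to the braid monoid. Some power $\mathbf w^e$ has the form
$\mathbf a\mathbf w_0\mathbf b$. Indeed, this holds for one minimal element of
the class by the theorem of Geck and Michel \cite[4.3.3]{GP}. It is preserved by
cyclic shifts, and these connect all minimal elements of an elliptic class
\cite[3.2.7]{GP}.

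Let $g\in BwB$. Call a set $\cX$ of Borel subgroups convex if it contains every
minimal gallery between two of its members. Suppose that $\cX$ is convex and
contains $g^iBg^{-i}$ for all $i$. Consecutive terms of this sequence are in
relative position $w$, so $\cX$ contains a gallery whose type is a word for
$\mathbf w^e$. A braid move replaces a minimal subgallery by another one with
the same ends, so the new gallery still lies in $\cX$. Hence $\cX$ contains two
opposite Borel subgroups.

Next, let $B'$ lie on a minimal gallery from $B_1$ to $B_2$. The three groups
have a common maximal torus. Every root common to $B_1$ and $B_2$ is a root of
$B'$, and every root of $B'$ is a root of $B_1$ or of $B_2$. So, for $u\in G$
and $\xi\in\Lie(G)^*$, the sets
\[\cX_u=\{B'\mid u\in R_u(B')\},\qquad \cX_\xi=\{B'\mid \xi(\Lie B')=0\}\]
are convex.

(a) If $u\in C_U(g)$, then $\cX_u$ contains all $g^iBg^{-i}$. So it contains two
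opposite Borel subgroups, and $u=1$. If $g\in UnU$ with $n\in\dot wT$, then the
image in $T$ of an element of $C_B(g)$ commutes with $n$, and hence lies in
$T^w$.

(b) Let $g\in C\cap BwB$. After right translation by $g^{-1}$, the tangent
spaces of $C$ and $BwB$ at $g$ contain $(1-\Ad g)\Lie G$ and $\Lie B$,
respectively. A linear form $\xi$ vanishing on both is fixed by $g$, so
$\cX_\xi$ contains all $g^iBg^{-i}$. Hence $\xi=0$. Thus the smooth varieties
$C$ and $BwB$ meet transversally, and $C\cap BwB$ has pure dimension $\dim
B+l(w)-c$. By (a), each $B$-orbit in it has dimension $\dim B$.
\end{proof}

\begin{rema}\label{sums}
Let $w\in W_\cL$, and suppose that $F$ fixes $w$ and $\cL$. Let
$\theta\in\Irr(T^F)$ be the characteristic function of $\cL$; it is fixed by
$w$. For $g\in BwB$ define $t(g)\in T$ by $g\in U\dot w\,t(g)U$. For a class
function $f$ on $G^F$ put
\[ S(f)=\frac1{|B^F|}\sum_{g\in(BwB)^F}f(g)\,\theta(t(g))^{-1}.\]
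Then $S(f)=f(h_w)$, where
\[ h_w=q^{l(w)}e_\theta\dot we_\theta,\qquad
e_\theta=\frac1{|B^F|}\sum_{b\in B^F}\theta(b)^{-1}b.\]
By the definition of $K_w^\cL$ and the trace formula, the characteristic
function $\kappa$ of $K_w^\cL$ is given by
\[\kappa(g)=\frac1{|B^F|}\sum_{h\in G^F,\ h^{-1}gh\in BwB}
\theta\bigl(t(h^{-1}gh)\bigr).\]
Thus we also have $S(f)=\langle f,\kappa\rangle$. A superscript $(m)$ will
indicate the same objects for $F^m$, formed with the $m$-th iterates of the
given isomorphisms.
\end{rema}

\begin{lem}\label{expo}
Let $A\in\hat G_\cL$ and $w\in W_\cL$. Let $F$ be a power of $F_0$ that fixes
$\cL$ and all members of $\hat G_\cL$. Suppose that there are $n\in\Z$ and
$\alpha\in\C^\times$ such that $S^{(m)}(\chi_{A,\phi_A}^{(m)})=n\alpha^m$ for
all $m\geq1$. Then $n=\pm\mu(x_A,w)$.
\end{lem}

\begin{proof}
The socle series of ${}^p\!H^iK_w^\cL$ is stable under Frobenius. Each layer is
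a sum of terms $A'\otimes V$ with $A'\in\hat G_\cL$, on which Frobenius acts as
$\phi_{A'}\otimes\psi$ for some $\psi\in\operatorname{GL}(V)$. Taking
eigenvalues of the maps $\psi$, we obtain
\[\kappa^{(m)}=\sum_j\varepsilon_j\alpha_j^m\chi^{(m)}_{A_j,\phi_{A_j}}.\]
Here $A_j$ runs over the composition factors of all the ${}^p\!H^iK_w^\cL$, the
sign $\varepsilon_j$ is $(-1)^i$, and $\alpha_j\neq0$. Orthonormality gives
$n\alpha^m=\sum_{A_j\cong A}\varepsilon_j\overline{\alpha_j}^{\,m}$ for all
$m\geq1$. Distinct exponential functions are linearly independent, so this
identity also holds for $m=0$. Now use \eqref{mult}.
\end{proof}

\begin{rema}\label{adapted}
In the setting of \ref{sums}, let $w$ be elliptic and minimal. We define a
character $\hat\theta$ of $T^w$ by
\[\hat\theta(z)=\theta(\beta(\tau)),\qquad
\text{where $\tau\in T$ and $\tau^{-1}F(\tau)=z$}.\]
Note that $\beta(\tau)\in T^F$ because $\beta(z)=1$, and that the choice of
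$\tau$ is irrelevant because $\theta$ is fixed by $w$. Clearly $\hat\theta\circ
F=\hat\theta$. If $\tau^{-1}F^m(\tau)=z$, then $\tau'=\tau F(\tau)\cdots
F^{m-1}(\tau)$ satisfies $\tau'^{-1}F(\tau')=z$. As $\theta^{(m)}$ is the
composite of $\theta$ with the norm map, $\hat\theta$ does not change when $F$
is replaced by $F^m$. So it depends only on $\cL$ and $w$.

Let $A$ be cuspidal, with supporting class $C$. Let $O$ be a $B$-orbit in $C\cap
BwB$, let $g\in O$, and put $Z=C_B(g)$. By Lemma~\ref{geom}(a) we may regard
$\hat\theta$ as a character of $Z$. We say that $O$ is \emph{adapted} if
$\lambda_g$ and $\hat\theta$ agree on $Z$. This does not depend on $g$.

Suppose that $A$ and $O$ are $F$-stable. By Lang's theorem we can take $g\in
O^F$. Let $f$ be a multiple of the characteristic function of $A$. We claim that
\begin{equation}\label{orbit}
\frac1{|B^F|}\sum_{g'\in O^F}f(g')\theta(t(g'))^{-1}=
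\begin{cases}f(g)\theta(t(g))^{-1}&\text{if $O$ is adapted},\\
0&\text{otherwise}.\end{cases}
\end{equation}
Indeed, for each $z\in Z$ there are $|B^F|$ elements $b\in B$ with
$b^{-1}F(b)=z$. As $z$ varies, the elements $bgb^{-1}$ run $|Z|$ times through
$O^F$. By \eqref{chi}, $f(bgb^{-1})=\lambda_g(z)f(g)$. If $\tau$ is the image of
$b$ in $T$, then $t(bgb^{-1})=\beta(\tau)t(g)$, and so
$\theta(t(bgb^{-1}))=\hat\theta(z)\theta(t(g))$. Hence the left hand side of
\eqref{orbit} equals
\[f(g)\theta(t(g))^{-1}\cdot\frac1{|Z|}\sum_{z\in Z}
\lambda_g(z)\hat\theta(z)^{-1},\]
which proves the claim.
\end{rema}

\begin{prop}\label{key}
Let $A$ be a cuspidal character sheaf with supporting class $C$, and let
$(\cL,w)$ be a test pair for $A$.
\begin{itemize}
\item[(a)] If $y\in W_\cL$ and $\mu(x_A,y)\neq0$, then $l(y)\geq c(A)$.
\item[(b)] We have $c(A)=l(w)$, and $C\cap BwB$ contains exactly one adapted
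$B$-orbit $O$.
\item[(c)] If $F$ fixes $A$, $\cL$ and $w$, then $O$ is $F$-stable, and every
multiple $f$ of the characteristic function of $A$ satisfies
\[f(g)=\theta(t(g))\,f(h_w)\qquad\text{for all $g\in O^F$}.\]
\end{itemize}
\end{prop}

\begin{proof}
(a) By \eqref{nonell}, $y$ is elliptic. Conjugating $(y,\cL)$, we may assume
that $y$ is minimal. If $C\cap ByB$ were empty, then all the sums in
Lemma~\ref{expo} (for $y$) would vanish, and so $\mu(x_A,y)=0$. Hence $C$ meets
$ByB$, and Lemma~\ref{geom}(b) applies.

(b) By (a) and \eqref{one} we have $c(A)\leq l(w)$, and this holds for every
cuspidal character sheaf. By Lemma~\ref{num}, the injection in \ref{cusppar} is
a bijection, and the two sides of these inequalities have the same sum. So each
of them is an equality.

Consequently, $C\cap BwB$ is a non-empty finite union of $B$-orbits. Let $n$ be
the number of adapted ones. Since $\beta$ is surjective, the orbits have
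representatives $g^1,\ldots,g^N$ in $U\dot wU$. Choose a power $F$ of $F_0$ as
in Lemma~\ref{expo} such that the $g^i$ lie in $G^F$ and are conjugate in $G^F$.
Normalise $\phi_A$ at $g^1$ as in \ref{cusp}. Then $\chi^{(m)}_{A,\phi_A}(g^i)=
q^{mc/2}$ and $t(g^i)=1$ for all $i$. By \eqref{orbit},
\[S^{(m)}\bigl(\chi^{(m)}_{A,\phi_A}\bigr)=n\,q^{mc/2}\qquad(m\geq1).\]
Lemma~\ref{expo} and \eqref{one} now give $n=1$.

(c) We have $\lambda_{F(g)}\circ F=\lambda_g$ and $\hat\theta\circ
F=\hat\theta$. So $F$ permutes the adapted orbits, and therefore fixes $O$. Sum
\eqref{orbit} over the $F$-stable orbits and use $S(f)=f(h_w)$.
\end{proof}

\begin{rema}\label{proof}
{\it Proof of Theorem~\ref{main}.} Here $\cL$ and $\theta$ are trivial, and
$c=l(w)$ by Proposition~\ref{key}.

(a) Since $T^w$ is finite, $C\cap U\dot wU$ consists of finitely many $U$-orbits,
say $M$. Choose representatives for them, and let $g$ be one that lies in the
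adapted $B$-orbit. Let $F$ be a power of $F_0$ such that the representatives lie
in $G^F$ and are conjugate in $G^F$. By Lemma~\ref{geom}(a) and Lang's theorem,
the rational points of each $U$-orbit form a free $U^F$-orbit. Putting
$e_U=|U^F|^{-1}\sum_{u\in U^F}u$, we obtain
\[\chi_g\bigl(q^{l(w)}e_U\dot we_U\bigr)=\frac1{|U^F|}
\sum_{g'\in(U\dot wU)^F}\chi_g(g')=Mq^{c/2}.\]
By Shoji's theorem, $\chi_g$ is a linear combination of unipotent characters. In
a unipotent representation every $U^F$-fixed vector is fixed by $B^F$, so $e_U$
and $e_\theta$ act in the same way. Hence the left hand side is $\chi_g(h_w)$.
By Proposition~\ref{key}(c), this equals $\chi_g(g)=q^{c/2}$. Thus $M=1$. As
every $B$-orbit in $BwB$ meets $U\dot wU$, the set $C\cap BwB$ is a single
$B$-orbit.

By He and Lusztig \cite[Theorem~3.6]{HL}, conjugation gives a bijection $U\times
U_w\dot w\to U\dot wU$ for every elliptic minimal $w$. So $C\cap U_w\dot w$ is a
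single point $g_1$. It is fixed by every Frobenius map that stabilises $C$ and
$U_w\dot w$. This applies to $F_0$, and to the map $F$ in (c).

(c) The element $h_w$ is the standard basis element $T_w$ of the Hecke algebra
of $(G^F,B^F)$. Consider the generic Hecke algebra of $W^F$ with parameters
$v^{2l(s)}$, where $s$ runs over the Coxeter generators of $W^F$. Let
$\epsilon_v$ be its character corresponding to $\epsilon\in\Irr(W^F)$. The value
$\epsilon_v(T_w)$ is a polynomial in $v$. It specialises to $\epsilon(w)$ at
$v=1$ and to $\rho_\epsilon(h_w)$ at $v=q^{1/2}$; see \cite[Chapters~8, 9]{GP}.
All other irreducible characters of $G^F$ vanish on $h_w$. So
Proposition~\ref{key}(c) gives, for all $g\in C^F\cap BwB$,
\[R_x(g)=P(q^{1/2}),\qquad\text{where}\quad
P(v)=\sum_{\epsilon\in\Irr(W^F)}\langle R_x,\rho_\epsilon\rangle\,
\epsilon_v(T_w).\]
Keep $\sigma$ fixed and let $f$ vary. The sheaf $A$ remains $F$-stable, because
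it is $F_0$-stable, and the polynomial $P$ does not change. By \ref{cusp},
$|P(q^{1/2})|=q^{c/2}$ for infinitely many $q$. Hence $P\overline P=v^{2c}$,
where the bar conjugates the coefficients. It follows that $P=P(1)v^c$. Thus
\[R_x(g)=P(1)\,q^{l(w)/2}\qquad\text{for all $g\in C^F\cap BwB$},\]
and $P(1)$ is the sum in (c).

(b) If $F$ is split, then $P(1)=\mu(x,w)=\pm1$, and it remains to find the sign.
By Proposition~\ref{key}(a) and (b), $w$ has minimal length among the $y\in W$
with $\langle\rho_x,R_y\rangle\neq0$. For such a $w$, the character $\rho_x$
occurs in the cohomology of the Deligne--Lusztig variety of $w$ only in degree
$l(w)$; see \cite[3.10(c)]{Lcbms}. So $\langle\rho_x,R_w\rangle=(-1)^{l(w)}$.
Since $w$ is elliptic and $\rho_x$ is cuspidal, we have
$(-1)^{l(w)}=(-1)^{\operatorname{rank}W}=\delta_x$. Therefore
\begin{equation}\label{plus}
\mu(x,w)=1.
\end{equation}
This finishes the proof. \qed
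\end{rema}

\begin{exmp}
In type $B_2$, the element $w$ is a Coxeter element, and
$R_x=\frac12(\rho_r-\rho_{\epsilon'}-\rho_{\epsilon''}+\rho_x)$. Here $r$ is the
reflection character and $\epsilon',\epsilon''$ are the linear characters other
than the trivial and the sign character. The corresponding values on $T_w$ are
$0$, $-v^2$, $-v^2$. Thus $P=v^2$ and $R_x(g_1)=q$. For $p=2$, this agrees with
the value found in \cite[Example~4.3]{G19} from the character table of
$\mathfrak S_6$.
\end{exmp}

\section{Non-cuspidal character sheaves and type $E_8$} \label{sec4}

In this section $F$ is split.

\begin{rema}\label{induce}
Let $A$ be any unipotent character sheaf on $G$. It is a direct summand of
$K=\operatorname{ind}_L^G(A_0)$, where $L$ is a standard Levi subgroup and $A_0$
is a cuspidal unipotent character sheaf on $L$. The group $L/Z(L)$ is simple or
trivial, and $A_0$ is pulled back from it. Normalise $\phi_{A_0}$ at the point
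$g_1\in L/Z(L)$ of Theorem~\ref{main}, or at the identity if $L=T$. Then
$\zeta_{A_0}=1$. The isomorphism $\phi_{A_0}$ induces an isomorphism $F^*K\cong
K$. Together with $\phi_A$, this defines an automorphism $\psi_A$ of
$V_A=\operatorname{Hom}(A,K)$.
\end{rema}

\begin{cor}\label{all}
There is a unique choice of $\phi_A$ for which all eigenvalues of $\psi_A$ are
$1$. With this choice $\zeta_A=1$, for every unipotent character sheaf $A$ and
every $q$. The choice for $F_0^f$ is the $f$-th iterate of the choice for $F_0$.
\end{cor}

\begin{proof}
This is Lusztig's reduction \cite[3.5]{L86}; we recall the argument. Let $\bar
K_y^G$ be the complex of \cite[12.1]{CS} for the trivial local system. By
\cite[13.10, 14.14]{CS}, in the form given in \cite[Theorem~3.6]{G19}, all
eigenvalues of Frobenius on $\operatorname{Hom}(A,{}^p\!H^j\bar K_y^G)$ are
equal to $\zeta_Aq^{(j-\dim G)/2}$. The same holds for $L$.

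Choose $y$ in the Weyl group of $L$, and $i$, such that
$V_0=\operatorname{Hom}(A_0,{}^p\!H^i\bar K_y^L)$ is non-zero. By
\cite[4.8]{CS}, induction takes ${}^p\!H^i\bar K_y^L$ to ${}^p\!H^j\bar K_y^G$,
where $j-\dim G=i-\dim L$. So $V_0\otimes V_A$ is a Frobenius-stable subspace of
$\operatorname{Hom}(A,{}^p\!H^j\bar K_y^G)$. Hence all eigenvalues of $\psi_A$
are equal to $\zeta_A/\zeta_{A_0}=\zeta_A$. Multiplying $\phi_A$ by $u$ divides
both $\psi_A$ and $\zeta_A$ by $u$, which gives the first two assertions. The
last one holds because $g_1$ is rational over $\F_p$ and iteration replaces
$\psi_A$ by a power.
\end{proof}

Any other choice is $u\phi_A$ for some scalar $u$, and its $m$-th iterate has
scalar $u^{-m}$. So the relation $\zeta^{(m)}=\zeta^m$ of \cite[Prop.~3.4]{G19}
is a consequence of Corollary~\ref{all}.

In type $E_8$ the description of $g_1$ simplifies, and no cross-section is
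needed to identify its class.

\begin{prop}\label{e8}
Let $G$ be of type $E_8$ and let $q$ be any prime power. Let $A$ be one of the
thirteen cuspidal character sheaves, with label $x$, supporting class $C$, and
$w$ as in Theorem~\ref{main}. Then exactly one conjugacy class of $G^F$
contained in $C^F$ meets $BwB$. For $g_1$ in this class we have
$R_x=\chi_{g_1}$. The value $R_x(g_1)$ is
\[ q^4,\quad q^5,\quad q^7,\quad q^{10},\quad q^{11},\quad q^{20}\]
for the six rows of Table~\ref{tab1}, respectively, and $C$ is as listed in the
row of $\rho_x$.
\end{prop}

\begin{proof}
All cuspidal character sheaves in type $E_8$ are unipotent. Each of the six
characteristic polynomials takes the value $1$ at $1$, so $T^w=1$. By
Lemma~\ref{geom}(a) and Theorem~\ref{main}(a), $B$ acts freely and transitively
on $C\cap BwB$. Hence $C^F\cap BwB$ is a single $B^F$-orbit. The values are
given by Theorem~\ref{main}(b). The last assertion holds because $c(A)=l(w)$ and
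the six lengths are distinct.
\end{proof}

\section{Non-unipotent cuspidal character sheaves} \label{sec5}

Let $F$ be split or twisted, and let $A$ be any $F$-stable cuspidal character
sheaf on $G$. Let $R_x$ be the corresponding almost character. Choose an
$F$-stable test pair $(\cL,w)$ as in \ref{stable}, let $\theta$ be as in
\ref{sums}, and let $O$ be the adapted orbit of Proposition~\ref{key}. Then
$O^F\neq\varnothing$, by Lang's theorem.

\begin{rema}\label{hecke}
For split $F$ we use the following standard facts on the principal series. Let
$\Phi_\cL$ be the set of roots $\alpha$ such that $\theta$ is trivial on
$\alpha^\vee(\F_q^\times)$. Its Weyl group is $W_\cL$; let $l'$ be the length
function of $W_\cL$ defined by the positive roots in $\Phi_\cL$. The character
$\theta$ has a unique extension $\tilde\theta$ to the inverse image of $W_\cL$
in $N_G(T)^F$ that is trivial on the Chevalley elements $n_\alpha$
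($\alpha\in\Phi_\cL$). The elements
\[ T_y=q^{(l'(y)-l(y))/2}\,\tilde\theta(\dot y)^{-1}h_y\qquad(y\in W_\cL)\]
form the standard basis of $e_\theta\C G^Fe_\theta$, as an Iwahori--Hecke
algebra of $W_\cL$ with parameter $q$; see \cite{Ki}, \cite{HK}. This labels the
constituents $\rho_{\theta,\epsilon}$ of $\operatorname{Ind}_{B^F}^{G^F}(\theta)$
by the characters $\epsilon\in\Irr(W_\cL)$.

In the Lusztig series of $\theta$, the character $\rho_{\theta,\epsilon}$ has
the label $x_\epsilon$, so that $\langle R_x,\rho_{\theta,\epsilon}\rangle=
\{x,x_\epsilon\}$. If $W_\cL=W$, this is the unipotent statement multiplied by a
linear character of $G^F$. Otherwise $G$ is classical and $p$ is odd, and it
expresses the compatibility of the Jordan decomposition with Harish-Chandra
theory; see \cite[Chapters~8, 9]{Lbook} and \cite[\S4.7]{GM}.
\end{rema}

\begin{thm}\label{nonuni}
Let $g_1\in O^F$. Then $R_x=\zeta_A\chi_{g_1}$, where
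\[\zeta_A=q^{-l(w)/2}\,\theta(t(g_1))\sum_\rho\langle R_x,\rho\rangle\,
\rho(h_w)\]
and $\rho$ runs over the irreducible constituents of
$\operatorname{Ind}_{B^F}^{G^F}(\theta)$. If $F$ is split, then
\[\zeta_A=\tilde\theta\bigl(\dot w\,t(g_1)\bigr).\]
\end{thm}

\begin{proof}
By \ref{cusp} and Proposition~\ref{key},
\[\zeta_A=q^{-l(w)/2}R_x(g_1)=q^{-l(w)/2}\theta(t(g_1))R_x(h_w).\]
Only the constituents of the induced character are non-zero on $e_\theta\C
G^Fe_\theta$. This gives the first formula.

If $F$ is split, then by \ref{hecke} it becomes
\[\zeta_A=\tilde\theta\bigl(\dot w\,t(g_1)\bigr)\,q^{-l'(w)/2}P(q^{1/2}),\qquad
P(v)=\sum_{\epsilon\in\Irr(W_\cL)}\{x,x_\epsilon\}\,\epsilon_v(T_w).\]
This holds for all powers of $F$, with the same polynomial $P$, and
$|\zeta_A|=1$ in each case. As in \ref{proof}, we conclude that
$P=\mu(x,w)v^{l'(w)}$. Finally, $\mu(x,w)$ is the product of the corresponding
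numbers for the irreducible factors of $W_\cL$. By Lemma~\ref{num}, applied to a
simple adjoint group of the relevant type, each cuspidal label of such a factor
belongs to a cuspidal unipotent character sheaf. So each of these numbers is $1$
by \eqref{plus}.
\end{proof}

\end{document}
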